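\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\iso}{\simeq}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\bfr}{\mathfrak{b}}
\newcommand{\pfr}{\mathfrak{p}}
\newcommand{\efr}{\mathfrak{e}}
\newcommand{\flag}{\mathcal{B}}
\newcommand{\gtil}{{\tilde{\mathfrak{g}}}}
\newcommand{\Ntil}{{\widetilde{\mathcal{N}}}}
\newcommand{\Acal}{\mathcal{A}}
\newcommand{\Ccal}{\mathcal{C}}
\newcommand{\Dcal}{\mathcal{D}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Fcal}{\mathcal{F}}
\newcommand{\Hcal}{\mathcal{H}}
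\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Pcal}{\mathcal{P}}
\newcommand{\J}{\mathbf{J}}
\newcommand{\Coh}{\operatorname{Coh}}
\newcommand{\DMF}{\operatorname{DMF}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Min}{\operatorname{Min}}
\newcommand{\id}{\operatorname{Id}}
\newcommand{\af}{{\operatorname{af}}}

\begin{document}

\title{Faithful braid group actions on matrix factorizations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a connected reductive group over an algebraically closed field of characteristic zero, acting on a non-empty smooth variety $X$. Arkhipov and Kanstrup made the extended affine braid group act on equivariant matrix factorizations on $\gtil\times T^*X$. We show that the kernel of this action is the group of characters of $G$ which become trivial in $\Pic^G(X)$. For semisimple $G$ the action is therefore always faithful. When $T^*X$ is replaced by any smooth $G$-variety over $\g^*$, we give a necessary and sufficient condition for faithfulness up to characters. The main step is that the affine braid group acts faithfully by spherical twists on the minimal resolution of every Kleinian singularity.
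\end{abstract}

\maketitle

\section{Introduction}
This paper determines the kernel of the action constructed by Arkhipov and Kanstrup in \cite{AK}. We begin with their setting.

\subsection{Equivariant matrix factorizations.}
Let $G$ be a connected reductive group over an algebraically closed field $k$ of characteristic zero. Let $\g$ be its Lie algebra, $\flag$ its flag variety and $\gtil=\{(x,\bfr)\in\g\times\flag\mid x\in\bfr\}$ its Grothendieck variety. A smooth $G$-variety $P$ with an equivariant morphism $\mu:P\to\g^*$ gives a potential
\[ w:\gtil\times P\to\mathbb{A}^1,\qquad (x,\bfr,p)\mapsto\langle\mu(p),x\rangle, \]
and an absolute derived category of equivariant matrix factorizations
\[ \Ccal_P:=\DMF^G(\gtil\times P,w). \]
When $P=T^*X$ and $\mu$ is the moment map, the main theorem of \cite{AK} says that the extended affine braid group $B_\af$ acts on $\Ccal_P$. The construction works for every $P$. As in \cite{AK} and \cite{BR}, an action means a homomorphism to the group of isomorphism classes of auto-equivalences. We do not discuss higher coherence.

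\subsection{The kernel of the action.}
The group $B_\af$ is generated by elements $T_\alpha$ for simple roots $\alpha$ and $\theta_\lambda$ for weights $\lambda$. Let $\X_0$ be the group of characters of $G$. For $\lambda\in\X_0$ the element $\theta_\lambda$ is central and only twists the equivariant structure. We prove the following.

\begin{thm}[Main theorem]\label{Main}
Let $P$ be a smooth $G$-variety and $\mu:P\to\g^*$ an equivariant morphism.
\begin{enumerate}
\item Suppose that for every simple factor of $\g$ the set $\mu(P)$ contains a nilpotent element whose component in that factor is not regular. If $b\in B_\af$ fixes the isomorphism class of every object of $\Ccal_P$, then $b=\theta_\lambda$ with $\lambda\in\X_0$.
\item If the condition in \textup{(1)} fails for some simple factor, then $T_\alpha^2$ acts as the identity for every simple root $\alpha$ of that factor.
\item If $X$ is a non-empty smooth $G$-variety, the kernel of the action on $\Ccal_{T^*X}$ is
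\[ \{\theta_\lambda\mid\lambda\in\ker(\X_0\to\Pic^G(X))\}. \]
\end{enumerate}
\end{thm}

For semisimple $G$ the condition in (1) is thus equivalent to faithfulness, and the action of \cite{AK} is faithful for every non-empty $X$. Along the way we show that for semisimple $G$ the Bezrukavnikov--Riche action on $D^b\Coh(T^*\flag)$ is faithful (corollary \ref{BRfaithful}). Both results rest on theorem \ref{Klein}, which says that the affine braid group of a Kleinian singularity, as well as its folded versions, acts faithfully by spherical twists.

\subsection{Earlier work.}
Faithfulness of actions by spherical twists was proved in finite type $A$ by Khovanov, Seidel and Thomas \cite{KS,ST}, and in finite type $ADE$ by Brav and Thomas \cite{BT}. Ishii, Ueda and Uehara \cite{IUU} treated affine type $A$, which is the unfolded type $A$ case of theorem \ref{Klein}; see also \cite{GTW}. The problem for the other Kleinian singularities goes back to Bridgeland \cite{Bri}, and Heng and Licata \cite[Conjecture 7.10]{HL} conjecture the analogous statement for all Coxeter types. We know of no earlier proof in affine types $D$ and $E$. Affine braid groups of type $A$ also act on matrix factorizations in the work of Oblomkov and Rozansky \cite{OR}.

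The closest results are in two recent preprints of OpenAI \cite{O1,O2}. They let an arbitrary Artin group act on a category enlarged by framing vertices, and in \cite{O2} a framing object detects non-trivial elements. The category of a Kleinian singularity has no such object. From these papers we take the idea of measuring parabolic cosets by the top layer of a complex and lowering paths by convexity. The difficult case is a tie, where that layer is proportional to the null vector of the Cartan matrix, and they exclude it by means of the frame. We handle ties without a frame in lemma \ref{Lock}. Our convex functions are support functions of the polytopes studied by Baumann, Kamnitzer and Tingley \cite{BKT}. A related convexity criterion for K3 categories is given by Fan, Lee and Li \cite{FLL}. No theorem from \cite{O1,O2,FLL} is used below.

\subsection{The structure of the paper.}
In section 2 we fix notation and recall the kernels of Bezrukavnikov and Riche.

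In section 3 we set up the action on $\Ccal_P$ and prove part (2) of the main theorem.

In sections 4 and 5 we prove faithfulness for Kleinian singularities. These two sections do not depend on the others.

In section 6 we restrict the Bezrukavnikov--Riche action to a subregular slice.

In section 7 we compare that action with the one on $\Ccal_P$ by a Koszul duality functor and complete the proof of the main theorem.

\section{The kernels of Bezrukavnikov and Riche}\label{Kernels}

Varieties are separated and of finite type over $k$. We write $\X$, $R$, $\Pi$ and $W$ for the weights, roots, simple roots and Weyl group of $G$. For $\alpha\in\Pi$ let $\Pcal_\alpha$ be the variety of minimal parabolic subalgebras of type $\alpha$. The fibers of $\flag\to\Pcal_\alpha$ are the \emph{lines of type $\alpha$}. Signs are chosen so that $\Ocal(\lambda)$ has degree $\langle\lambda,\alpha^\vee\rangle$ on them.

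The group $B_\af$ has generators $T_y$ for $y\in W\ltimes\X$, with $T_yT_{y'}=T_{yy'}$ whenever the lengths add. It is also generated by the $T_\alpha$ and the Bernstein elements $\theta_\lambda$. These satisfy the finite braid relations, $\theta_\lambda\theta_{\lambda'}=\theta_{\lambda+\lambda'}$, and
\begin{equation}\label{Bernstein}
T_\alpha\theta_\lambda=\theta_\lambda T_\alpha\ \text{ if }\langle\lambda,\alpha^\vee\rangle=0,\qquad
\theta_\lambda=T_\alpha\theta_{\lambda-\alpha}T_\alpha\ \text{ if }\langle\lambda,\alpha^\vee\rangle=1.
\end{equation}
See \cite[Chapter 3]{Mac} and \cite[Section 1.1]{BR}.

Choose a central isogeny $G'\to G$, where $G'$ is the product of a torus and simply connected simple groups $G_1,\dots,G_d$. Then
\[ B_\af\subset B_\af(G')=B_\af(G_1)\times\dots\times B_\af(G_d)\times\X_0(G'), \]
and the half sum of positive roots $\rho$ is a weight of $G'$. Each $G$-equivariant category below is the direct summand of the $G'$-equivariant one on which the kernel of the isogeny acts trivially. The generators of $B_\af$ preserve this summand. We may therefore carry out all constructions for $G'$.

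Put $\flag_\alpha=\flag\times_{\Pcal_\alpha}\flag$. A point of it is a pair $\bfr_1,\bfr_2$ inside some $\pfr\in\Pcal_\alpha$. Identify $\pfr/\operatorname{rad}\pfr$ with $\operatorname{Sym}^2k^2$, so that $\bfr_i$ is the preimage of $l_i\cdot k^2$ for a line $l_i$. The preimages of $l_1l_2$ form a vector bundle $\efr$ on $\flag_\alpha$, of corank one in both $\bfr_1$ and $\bfr_2$. Its total space is the correspondence $Z_\alpha\subset\gtil\times_\g\gtil$ of \cite{BR}. The equivariant line bundle $\bfr_1/\efr$ has bidegree $(-1,1)$ on the fibers over $\Pcal_\alpha$ and is trivial on the diagonal. Hence
\[ L:=\bfr_1/\efr\iso\Ocal(-\rho,\rho). \]
The natural map $L\to\pfr/\bfr_2$ vanishes exactly on the diagonal, to order one.

Let $\Ntil=T^*\flag=\{(\bfr,\xi)\mid\xi\in\bfr^\perp\}$. The section $\xi|_\pfr$ of $(\pfr/\bfr)^*=\Ocal(-\alpha)$ cuts out a smooth divisor $\Ntil_\alpha\subset\Ntil$. On the $\mathbb{P}^1$-bundle $\{(\bfr_1,\bfr_2,\xi)\mid\xi\in\bfr_2^\perp\}$ over $\Ntil$ we have the section
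\[ \eta:=\xi|_{\bfr_1}\in L^{-1}. \]
Its divisor $Z'_\alpha$ is the sum of the diagonal and the preimage of $\Ntil_\alpha$. This is the second correspondence of \cite{BR}. Both correspondences are symmetric in the two factors.

\begin{thm}\cite[Sections 1.5--1.6]{BR}\label{BRthm}
\begin{enumerate}
\item The kernels $\Ocal_{Z_\alpha}$ and $\Ocal_\Delta(\lambda)$ in $D^b\Coh^{G'}(\gtil\times\gtil)$ satisfy the relations of $T_\alpha$ and $\theta_\lambda$ under convolution. The inverse of $\Ocal_{Z_\alpha}$ is $\Ocal_{Z_\alpha}(-\rho,\rho-\alpha)$.
\item The kernels $\Ocal_{Z'_\alpha}$ and $\Ocal_\Delta(\lambda)$ define an action $b\mapsto\J_b$ of $B_\af(G')$ on $D^b\Coh^{G'}(\Ntil)$ and on $D^b\Coh(\Ntil)$.
\end{enumerate}
\end{thm}

We identify $\g^*$ with $\g$ when speaking of nilpotent elements. By \cite[Section 3.10]{Ste}, an element of $\g^*$ annihilates some $\pfr\in\Pcal_\alpha$ if and only if it is nilpotent and its component in the simple factor containing $\alpha$ is not regular. These elements form the closure of the orbit which is subregular in that factor and regular in the others. Each of their Springer fibers contains a line of type $\alpha$.

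\section{Convolution on matrix factorizations}

For an invariant function $f$ on a smooth $G$-variety $Z$, let $\DMF^G(Z,f)$ be the absolute derived category of coherent equivariant factorizations of $f$. It is a full subcategory of its quasi-coherent version. We use derived pull-back, push-forward and tensor product as in \cite{BFK,EP} and \cite[Section 5]{AK}. They may be computed termwise on factorizations whose terms are acyclic for the functor in question. They satisfy the projection formula, and base change when one of the two maps is flat. Proper push-forward preserves the coherent category.

A bounded complex of sheaves killed by $f$ becomes a factorization once its grading is reduced modulo $2$. For $f=0$ the even and odd cohomology sheaves are functors on $\DMF^G(Z,0)$. The next lemma is a standard part of the comparison with singularity categories \cite{Orl}.

\begin{lemma}\label{Fold}
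Assume that $f$ is not a zero divisor and let $Z_0$ be its zero scheme. The exact functor $D^b\Coh^G(Z_0)\to\DMF^G(Z,f)$ kills the restrictions of equivariant vector bundles on $Z$. If $Z_0$ is smooth, it is zero.
\end{lemma}
\begin{proof}
For a vector bundle $\Ecal$, the sheaf $\Ecal|_{Z_0}$ is the cokernel of an injection between the contractible factorizations $(\Ecal,\Ecal,1,f)$ and $(\Ecal,\Ecal,f,1)$. Any equivariant coherent sheaf $\Fcal$ on $Z_0$ has a resolution by such restrictions. If $\Fcal_n$ is the $n$-th syzygy, the connecting morphism $\Fcal\to\Fcal_n[n]$ therefore becomes invertible. When $Z_0$ is smooth, $\Coh^G(Z_0)$ has finite homological dimension, so this morphism is zero for large $n$.
\end{proof}

Let $q_1,q_2:Z_\alpha\times P\to\gtil\times P$ be the projections. They are proper and $w\circ q_1=w\circ q_2$. The following is the action of \cite{AK}. Their functor $\kappa$ is set up for perfect dg-modules, and we give the argument in a form which applies to all bounded ones.

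\begin{prop}\label{Action}
The assignments $T_\alpha\mapsto Rq_{1*}Lq_2^*$ and $\theta_\lambda\mapsto-\otimes\Ocal(\lambda)$ define an action of $B_\af$ on $\Ccal_P$. The functor $L(\id\times\mu)^*:\Ccal_{\g^*}\to\Ccal_P$ commutes with the actions.
\end{prop}
\begin{proof}
Let $\Acal=\Ocal_{\gtil\times\gtil}\otimes\Lambda(\g^*)$ be the Koszul dg-algebra of the map $x_1-x_2:\gtil\times\gtil\to\g$, with $\g^*$ in degree $-1$. For a bounded equivariant quasi-coherent dg-module $K$ put
\[ \kappa(K):=(K\boxtimes\Ocal_P,\ d_K+\mu), \]
where $\mu\in\g^*\otimes\Ocal(P)$ acts through $\Acal$. This is a factorization of $w_1-w_2$ on $\gtil\times\gtil\times P$, where $w_i$ is the pull-back of $w$ from the $i$-th copy of $\gtil$. If $K$ is acyclic, its canonical truncations filter $\kappa(K)$ by factorizations with one invertible differential, and these are contractible. Hence $\kappa$ inverts quasi-isomorphisms. Put $\mathsf{F}_K:=Rp_{1*}(\kappa(K)\otimes^Lp_2^*(-))$, where $p_1,p_2$ are the projections to $\gtil\times P$.

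Truncating a resolution by induced modules, we may replace $K$ by a bounded dg-module with $\Ocal$-flat terms. For two such modules, $p_{12}^*K\otimes p_{23}^*K'$ is a dg-module over $p_{13}^*\Acal$ in which $\xi\in\g^*$ acts by $\xi\otimes1+1\otimes\xi$. The formula for $\kappa$ turns it into $p_{12}^*\kappa(K)\otimes p_{23}^*\kappa(K')$. Using coinduced modules, resolve it by a bounded dg-module with $p_{13*}$-acyclic terms, and let $K*K'$ be the push-forward. The terms stay acyclic after $\boxtimes\,\Ocal_P$, so $\kappa(K*K')$ is the convolution of $\kappa(K)$ and $\kappa(K')$. Base change and the projection formula give $\mathsf{F}_K\mathsf{F}_{K'}\iso\mathsf{F}_{K*K'}$. The complex underlying $K*K'$ is the ordinary convolution.

The kernels in theorem \ref{BRthm}(1) and their inverses are sheaves on $\gtil\times_\g\gtil$, hence dg-modules in degree $0$. By the projection formula the associated functors preserve $\Ccal_P$, and for $T_\alpha$ and $\theta_\lambda$ they are the functors in the statement. Take a word in the generators and their inverses which represents $1$. By theorem \ref{BRthm} the only cohomology of the corresponding product of dg-modules is $\Ocal_\Delta$ in degree $0$. By truncation the product is quasi-isomorphic to $\Ocal_\Delta$ as a dg-module, so the word acts as the identity.

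The last claim follows from base change, since $p_1$ is flat and $\kappa(K)$ is pulled back from $\gtil\times\gtil\times\g^*$.
\end{proof}

Since $[2]=\id$ on matrix factorizations, the next proposition proves part (2) of theorem \ref{Main}.

\begin{prop}\label{Degenerate}
If no element of $\mu(P)$ annihilates any $\pfr\in\Pcal_\alpha$, then $T_\alpha$ acts on $\Ccal_P$ as $[1]$.
\end{prop}
\begin{proof}
Let $\gtil_\alpha=\{(x,\pfr)\in\g\times\Pcal_\alpha\mid x\in\pfr\}$ and $V=\gtil\times_{\gtil_\alpha}\gtil$. Inside the total space of $\bfr_1$ over $\flag_\alpha$, the scheme $V$ is cut out by the composition $\bfr_1\to L\to\pfr/\bfr_2$. So $V$ is the divisor $Z_\alpha+\Delta$. As $L$ is trivial on the diagonal, there is an exact sequence
\[ 0\to\Ocal_\Delta\to\Ocal_V\to\Ocal_{Z_\alpha}\to0. \]
Moreover $V$ has the expected dimension, so $\Ocal_V$ is the derived pull-back of the structure sheaf of the diagonal of $\gtil_\alpha\times\gtil_\alpha$.

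The function $\langle\mu(p),x_1-x_2\rangle$ on $\gtil_\alpha\times\gtil_\alpha\times P$ has no critical points, because its derivative along $x_1\in\pfr_1$ is $\mu(p)|_{\pfr_1}\ne0$. By lemma \ref{Fold} the structure sheaf of the diagonal times $P$ is zero as a factorization. Pulling back gives $\kappa(\Ocal_V)=0$, whence $\kappa(\Ocal_{Z_\alpha})\iso\kappa(\Ocal_\Delta)[1]$.
\end{proof}

\section{Spherical twists for Kleinian singularities}\label{Twists}

\subsection{Statement}
Let $Y$ be the minimal resolution of a Kleinian singularity, with exceptional curves $C_1,\dots,C_n$ and fundamental cycle $F=\sum_{i\ge1}\delta_iC_i$. Put $\delta_0=1$. Let $\Dcal\subset D^b\Coh(Y)$ consist of the complexes supported on $F$. We recall the following from \cite{KV,VdB,Bri}. The category $\Dcal$ is $2$-Calabi--Yau. It has a bounded t-structure whose heart $\Hcal$ is of finite length, with simple objects
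\[ S_0=\Ocal_F,\qquad S_i=\Ocal_{C_i}(-1)[1]\quad(i\ge1). \]
These objects are spherical, and the Euler form $\chi(S_i,S_j)$ is an affine Cartan matrix of type $ADE$ with null vector $(\delta_i)$. In sections 4 and 5, cohomology, subobjects and quotients refer to $\Hcal$.

Let $\Gamma$ be a group of automorphisms of $Y$, possibly trivial, such that distinct exceptional curves in one orbit are disjoint. It permutes the $S_i$ and fixes $S_0$. Let $\Sigma$ be its set of orbits on $\{0,\dots,n\}$. For $s\in\Sigma$ put $S_s=\bigoplus_{i\in s}S_i$, and let $\Phi_s$ be the product of the commuting \emph{inverse} spherical twists in the $S_i$ with $i\in s$. Thus $\Phi_sS_i\iso S_i[1]$ for $i\in s$, and there is a triangle
\begin{equation}\label{Triangle}
\Phi_sE\to E\to\bigoplus_{i\in s}\bigoplus_l\Hom(E,S_i[l])^*\otimes S_i[l]\to\Phi_sE[1].
\end{equation}

Let $\V$ be the affine space of $\Gamma$-invariant homomorphisms $\zeta:K_0(\Dcal)\to\R$ with $\sum_i\delta_i\zeta(S_i)=1$. Write $\zeta_s:=\zeta(S_i)$ for any $i\in s$, and put
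\[ s\zeta:=\zeta\circ\Phi_s=\zeta-\zeta_s\,\chi(S_s,-). \]
The numbers $\chi(S_s,S_j)$, with one $j$ chosen from each orbit, form an indecomposable generalized Cartan matrix with a positive null vector. So these reflections generate an affine Weyl group $(\mathsf{W},\Sigma)$ acting on $\V$. Its fundamental alcove is the simplex where all $\zeta_s\ge0$. Let $\omega_s$ be the vertex opposite to the wall $\zeta_s=0$. For $\zeta$ in this alcove, $(w^{-1}\zeta)_s$ is $\ge0$ if $ws>w$ and $\le0$ if $ws<w$.

Let $A$ be the Artin group of $(\mathsf{W},\Sigma)$, with generators $\sigma_s$ and positive lifts $\sigma_w$ of the elements $w\in\mathsf{W}$. Then $\sigma_s\mapsto\Phi_s$ defines an action of $A$. Indeed, suppose $sr$ has finite order $m>1$. The subdiagram on $s\cup r$ is a union of copies of $A_1$, $A_2$, $A_3$ or $D_4$, with Coxeter number $m$. The two alternating products of length $m$ expand to reduced words for its longest element, so they agree by the braid relations of \cite{ST}.

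\begin{thm}\label{Klein}
If $a\in A$ satisfies $aS_s\iso S_s$ for all $s\in\Sigma$, then $a=1$.
\end{thm}

The proof is completed at the end of section \ref{Heights}. For $I\subset\Sigma$ let $\Hcal_I$ be the Serre subcategory generated by the $S_s$ with $s\in I$.

\begin{lemma}\label{Basic}
Let $M\in\Hcal$, $E\in\Dcal$ and $s\in\Sigma$.
\begin{enumerate}
\item $\Phi_sM$ lies in degrees $-1$ and $0$. It lies in $\Hcal$ if $\Hom(S_s,M)=0$. In particular $\Phi_s$ preserves $\Dcal^{\le0}$, the functor $\phi_s:=H^0\Phi_s$ on $\Hcal$ is right exact, and $H^0(\Phi_sE)=\phi_sH^0(E)$ for $E\in\Dcal^{\le0}$.
\item For $i\notin s$ the multiplicities of $S_i$ in $H^l(E)$ and $H^l(\Phi_sE)$ agree.
\item If $E\in\Dcal^{\le0}$, then $\Phi_s^{-1}E\in\Dcal^{\le0}$ if and only if $\Hom(E,S_s)=0$. In particular $\Hom(\phi_sM,S_s)=0$.
\item If $\Hom(M,S_s)=0$, then $\Phi_s^{-1}M\in\Hcal$ and $M$ is a quotient of $\phi_sM$.
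\end{enumerate}
\end{lemma}
\begin{proof}
For $E=M$ the third term of \eqref{Triangle} lies in degrees $-2,-1,0$. Since the $S_i$ are simple, $M$ surjects onto its $H^0$. By duality its $H^{-2}$ is $\bigoplus_{i\in s}\Hom(S_i,M)\otimes S_i$. This proves (1), and (2) follows from the same triangle.

For $E\in\Dcal^{\le0}$ the cohomology of $\Phi_s^{-1}E$ in positive degrees lies in $\Hcal_{\{s\}}$ by (2). It therefore vanishes if and only if $\Hom(\Phi_s^{-1}E,S_s[-l])=\Hom(E,S_s[1-l])$ is zero for all $l\ge1$. For $l\ge2$ this is automatic, which gives (3). Finally, $\Phi_s^{-1}$ preserves $\Dcal^{\ge0}$ by adjunction, so (4) follows from (3) and \eqref{Triangle}.
\end{proof}

\subsection{Convex functions}
For $M\in\Hcal$ define
\[ h_M:\V\to\R_{\ge0},\qquad h_M(\zeta):=\max\{\zeta(Q)\mid Q\text{ is a quotient of }M\}. \]
The quotients have finitely many classes, so $h_M$ is convex and piecewise affine. The next lemma is close to the description of reflection functors in \cite{BKT}.

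\begin{lemma}\label{Convex}
\begin{enumerate}
\item If $\zeta_s\le0$, then $h_{\phi_sM}(s\zeta)=h_M(\zeta)$.
\item If $\zeta$ lies in the fundamental alcove, then $h_M(w^{-1}\zeta)=\zeta(H^0(\sigma_wM))$ for all $w\in\mathsf{W}$. In particular $h_M$ is affine on every alcove.
\item If $\Hom(M,S_s)=0$ and $\zeta_s\le0$, then $h_M(s\zeta)\le h_M(\zeta)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Dividing a quotient by a subobject $S_i$ with $i\in s$ does not decrease $\zeta$. So $h_M(\zeta)=\zeta(Q)$ for a quotient $Q$ with $\Hom(S_s,Q)=0$. Then $\Phi_sQ$ is a quotient of $\phi_sM$ and $(s\zeta)(\Phi_sQ)=\zeta(Q)$.

Conversely, let $Q'$ be a quotient of $\phi_sM$. By lemma \ref{Basic}(3),(4) the object $Q=\Phi_s^{-1}Q'$ lies in $\Hcal$, and $\Phi_sM\to Q'$ comes from a morphism $M\to Q$. Its cokernel is killed by $\phi_s$, so it lies in $\Hcal_{\{s\}}$ by lemma \ref{Basic}(2). The value of $\zeta$ on the image of $M$ is therefore at least $\zeta(Q)=(s\zeta)(Q')$.

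(2) For $w=1$ this is clear. If $ws<w$, then $h_M(w^{-1}\zeta)=h_{\phi_sM}((ws)^{-1}\zeta)$ by (1), and we use induction on the length.

(3) By lemma \ref{Basic}(4) we have $h_M\le h_{\phi_sM}$. Now apply (1).
\end{proof}

Let $m(M)$ be the minimum of $h_M$ and let $\Min(M)\subset\V$ be the convex polyhedron on which it is attained. The lemma implies $m(\phi_sM)\ge m(M)$. We need a condition which forces equality and is inherited by $M$ from $\phi_sM$.

\begin{defin}
A quotient $Q$ of $M$ is \emph{tight} if $\zeta(Q)=m(M)$ for all $\zeta\in\Min(M)$. The object $M$ is \emph{locked} if the following holds: whenever $M\twoheadrightarrow Q_1\twoheadrightarrow Q_2$ are tight quotients and $N=\ker(Q_1\to Q_2)$ is non-zero, we have $\Hom(M,N)\ne0$.
\end{defin}

\begin{lemma}\label{Lock}
Let $M'\in\Hcal$ and assume that $M=\phi_sM'$ is locked. Then $M'$ is locked and $m(M')=m(M)$.
\end{lemma}
\begin{proof}
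Recall that $\Hom(M,S_s)=0$. We first show that
\[ \Min^+:=\{\zeta\in\Min(M)\mid\zeta_s>0\} \]
is not empty. If it were empty, lemma \ref{Convex}(3) would force $\Min(M)$ into the wall $\zeta_s=0$. Choose $\zeta$ in the relative interior of $\Min(M)$, and let $Q$ be any quotient with $\zeta(Q)=m(M)$. An affine function which attains its maximum over $\Min(M)$ at $\zeta$ is constant there, so $Q$ is tight. If $Q$ contained some $S_i$ with $i\in s$, then $Q/S_i$ would be tight as well. Since $M$ is locked, this would give $\Hom(M,S_i)\ne0$. Hence $\Hom(S_s,Q)=0$. Also $\Hom(Q,S_s)=0$, so duality gives
\[ \chi(S_s,Q)=-\dim\Ext^1(S_s,Q)\le0. \]
This holds for every quotient attaining the maximum at $\zeta$. Therefore $\zeta+\epsilon\chi(S_s,-)$ lies in $\Min(M)$ for small $\epsilon>0$. Its $s$-coordinate is $2\epsilon$, a contradiction.

By lemma \ref{Convex}(1) we have $h_{M'}(s\zeta)=h_M(\zeta)$ on the open half-space $\zeta_s>0$. So the points of $s\Min^+$ are local minima of the convex function $h_{M'}$. It follows that $m(M')=m(M)$ and $s\Min^+\subset\Min(M')$.

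Let $Q$ be a tight quotient of $M'$ and let $\zeta\in\Min^+$. Since $Q$ maximizes $s\zeta$ and $(s\zeta)_s<0$, we have $\Hom(S_s,Q)=0$. So $\Phi_sQ$ is a quotient of $M$, and $\zeta(\Phi_sQ)=m(M)$. As $\Min^+$ is non-empty and open in $\Min(M)$, the quotient $\Phi_sQ$ is tight.

Now let $0\to N\to Q_1\to Q_2\to0$ come from two tight quotients of $M'$, with $N\ne0$. None of the three terms receives a non-zero map from $S_s$, so $\Phi_s$ takes this sequence to an exact sequence in $\Hcal$. Since $M$ is locked,
\[ \Hom(M',N)=\Hom(\Phi_sM',\Phi_sN)=\Hom(M,\Phi_sN)\ne0.\qedhere \]
\end{proof}

\section{Heights of parabolic cosets}\label{Heights}

\subsection{Cosets of finite type}
For $I\subsetneq\Sigma$ the group $\mathsf{W}_I$ is finite, and the subgroup $A_I$ generated by the $\sigma_s$ with $s\in I$ is its Artin group \cite{vdL}. Let $A_I^+$ be the positive monoid and $\Delta_I$ the lift of the longest element $w_I$. Order each coset $A_Ic$ by declaring $a\le a'$ if $a'\in A_I^+a$. By \cite{BS,Del} this is a lattice with finite intervals, and the meet of $\sigma_s^{-1}a$ and $\sigma_r^{-1}a$ is $\Delta_{\{s,r\}}^{-1}a$. For $E\in\Dcal$ put
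\[ U(E):=\{a\in A\mid aE\in\Dcal^{\le0}\}. \]
This set is stable under left multiplication by every $\sigma_s$. The following lemma is a variant of the method of Brav and Thomas \cite{BT}.

\begin{lemma}\label{Finite}
Let $I\subsetneq\Sigma$, $c\in A$ and $E\in\Dcal$.
\begin{enumerate}
\item If $cE\in\Dcal^{\le N}$ with $N\ge0$, and $H^l(cE)\in\Hcal_I$ for all $l>0$, then $\Delta_I^Nc\in U(E)$.
\item Any two elements of $U(E)\cap A_Ic$ have a common lower bound in this set.
\item If $E\in\Hcal$ and $\Hom(E,S_s)\ne0$ for all $s\in I$, then $U(E)\cap A_I=A_I^+$.
\item If $E$ is a shift of a semisimple object of $\Hcal$ containing every $S_i$, then $U(E)\cap A_Ic$ is empty or has a least element.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix $\zeta$ in the interior of the fundamental alcove.

(1) For $M\in\Hcal_I$ lemma \ref{Convex}(2) gives $\zeta(H^0(\Delta_IM))=h_M(w_I\zeta)=0$, so $H^0(\Delta_IM)=0$. Thus $\Delta_I$ lowers the top degree of a complex whose top cohomology lies in $\Hcal_I$. By lemma \ref{Basic}(2) we can iterate.

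(2) We claim that $\sigma_wS_i\in\Hcal$ if $i\in r$ and $wr>w$. By induction on the length and lemma \ref{Basic}(1), this object lies in degrees $-1$ and $0$. Since
\[ \zeta(H^0(\sigma_wS_i))=h_{S_i}(w^{-1}\zeta)=(w^{-1}\zeta)(S_i)=\zeta(\sigma_wS_i), \]
its $H^{-1}$ vanishes, as claimed.

Let $K\subset I$ have two elements and suppose that $\sigma_s^{-1}a\in U(E)$ for both $s\in K$. Then $\Hom(aE,\Hcal_K)=0$. For $w\in\mathsf{W}_K$ and $r\in K$ with $wr>w$ we have $\sigma_wS_r\in\Hcal_K$, so $\Hom(\sigma_w^{-1}aE,S_r)=0$. By lemma \ref{Basic}(3) and induction, $\sigma_w^{-1}a\in U(E)$ for all $w\in\mathsf{W}_K$. In particular $\Delta_K^{-1}a\in U(E)$.

Now take $a_1,a_2\in U(E)\cap A_Ic$ and consider the finite set $U(E)\cap[a_1\wedge a_2,a_1\vee a_2]$. We have just shown that the moves $a\mapsto\sigma_s^{-1}a$ inside this set are locally confluent. Both $a_1$ and $a_2$ are reached from $a_1\vee a_2$ by such moves. By the diamond lemma they have a common lower bound in the set.

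(3) By lemma \ref{Basic}(3) the element $1$ is minimal in $U(E)\cap A_I$. By (2) it is the least element.

(4) Put $E_I=\bigoplus_{s\in I}S_s$. For some $N\ge0$ the object $c^{-1}E_I[N]$ is an iterated extension of summands of the objects $E[l]$ with $l\ge0$. So if $a\in A_I$ and $ac\in U(E)$, then $aE_I\in\Dcal^{\le N}$. By (1) and (3) we get $\Delta_I^Na\in A_I^+$. Hence $U(E)\cap A_Ic$ is bounded below. If non-empty, it has a minimal element, which is least by (2).
\end{proof}

\subsection{Lowering paths}
Put $\hat s=\Sigma\setminus\{s\}$. Consider the graph whose vertices of type $s$ are the cosets $A_{\hat s}a$, two vertices of different types being adjacent when the cosets meet. It is connected, because the subgroups $A_{\hat s}$ generate $A$.

For $a\in A$ define a map from the vertices of the alcoves in $\V$ to this graph by
\[ \iota_a(w^{-1}\omega_r):=A_{\hat r}\sigma_wa. \]
It is well defined, since $A_{\hat r}\sigma_w$ depends only on $\mathsf{W}_{\hat r}w$, and it preserves adjacency. A vertex $\zeta$ with $\zeta_s\ge0$ can be written as $w^{-1}\omega_r$ with $ws>w$. Hence
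\begin{equation}\label{Half}
\iota_{\sigma_sa}(\zeta)=\iota_a(s\zeta)\qquad\text{if }\zeta_s\ge0.
\end{equation}

Let $E$ be a shift of $\bigoplus_sS_s^{\oplus e_s}$ with all $e_s\ge1$. For a vertex $v=A_{\hat s}a$ put
\[ f_l(v):=\omega_s(H^l(aE)). \]
By lemma \ref{Basic}(2) this does not depend on $a\in v$. The numbers $f_l(v)$ are not all zero, since $aE$ generates $\Dcal$ as a thick subcategory. The \emph{height} of $v$ is the pair $(l,f_l(v))$, where $l$ is maximal with $f_l(v)\ne0$. Heights are ordered lexicographically. The $f_l(v)$ are non-negative rational numbers with bounded denominators, so the heights above any given one are well ordered.

For $a\in U(E)$ put $M_a:=H^0(aE)$. Then $M_{\sigma_sa}=\phi_sM_a$, and lemma \ref{Convex}(2) gives
\begin{equation}\label{Apartment}
f_0(\iota_a\zeta)=h_{M_a}(\zeta),\qquad f_l(\iota_a\zeta)=0\quad(l>0).
\end{equation}
Given $\zeta$, let $\zeta'\in\{\zeta,s\zeta\}$ satisfy $\zeta'_s\ge0$. Lemma \ref{Convex}(1),(3) gives
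\begin{equation}\label{Reflect}
h_{M_a}(s\zeta')=h_{M_{\sigma_sa}}(\zeta')\le h_{M_{\sigma_sa}}(\zeta).
\end{equation}

\begin{prop}\label{Connected}
Any two vertices are joined by a path on which the height never exceeds the larger of their two heights.
\end{prop}
\begin{proof}
Choose a path between them whose maximal height is as small as possible, and suppose that this height exceeds those of the endpoints. After shifting $E$ we may assume that it is $(0,t)$. Call a vertex \emph{low} if its height is less than $(0,t)$. A \emph{low component} is a connected component of the full subgraph of low vertices. Write $U=U(E)$. For $a\in U$ put
\[ \Lambda(a):=\{\iota_a\zeta\mid\zeta\text{ is a vertex with }h_{M_a}(\zeta)<t\}. \]
By \eqref{Apartment} this is the set of low vertices in the image of $\iota_a$. Since $h_{M_a}$ is affine on alcoves, $\Lambda(a)$ is non-empty if and only if $m(M_a)<t$.

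\emph{Step 1. A non-empty $\Lambda(a)$ lies in one low component.} By convexity, $h_{M_a}<t$ on the segment between any two vertices where $h_{M_a}<t$. Each open simplex met by the segment then has a vertex where $h_{M_a}<t$. Of two consecutive such simplices one is a face of the other, so these vertices form a path.

\emph{Step 2. If $a\in U$ and $\Lambda(\sigma_sa)\ne\emptyset$, then $\Lambda(\sigma_sa)$ meets $\Lambda(a)$.} This follows from \eqref{Reflect} and \eqref{Half}.

For a vertex $v$ of height $(0,t)$, lemma \ref{Finite}(1),(4) shows that $U\cap v$ has a least element $a_v$. Call $v$ \emph{descending} if $\Lambda(a_v)\ne\emptyset$, and in that case let $[v]$ be the low component containing $\Lambda(a_v)$. By steps 1 and 2,
\begin{equation}\label{Descend}
\text{if }a\in U\cap v\text{ and }\Lambda(a)\ne\emptyset,\text{ then }v\text{ is descending and }\Lambda(a)\subset[v].
\end{equation}

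In the next two steps $v$ has height $(0,t)$ and type $s$, and $u$ is a neighbor of $v$ of type $r$ and height at most $(0,t)$. Take $c\in u\cap v$ and put $I=\Sigma\setminus\{s,r\}$. Then $H^l(cE)\in\Hcal_I$ for $l>0$. By lemma \ref{Finite}(1),(4) the set $U\cap A_Ic\subset u\cap v$ has a least element $a$.

\emph{Step 3. If $u$ is low, then $v$ is descending and $u\in[v]$.} Indeed, $u=\iota_a\omega_r\in\Lambda(a)$, and \eqref{Descend} applies.

\emph{Step 4. If $u$ has height $(0,t)$ and $v$ is descending, then $u$ is descending and $[u]=[v]$.} By \eqref{Descend} it is enough to show that $\Lambda(a)\ne\emptyset$. Suppose not. Then $m(M_a)=t$, and both $\omega_s$ and $\omega_r$ lie in $\Min(M_a)$. We claim that $M_a$ is locked.

If $M_a/K$ is tight, then $\omega_s(K)=\omega_r(K)=0$, because $\omega_s(M_a)=\omega_r(M_a)=t$. So $K\in\Hcal_I$. A non-zero kernel $N$ between two tight quotients therefore contains some $S_i$ whose orbit $s'$ lies in $I$. By minimality of $a$ and lemma \ref{Basic}(3) we have $\Hom(M_a,S_{s'})\ne0$. The isomorphism class of $aE$ is $\Gamma$-invariant, so $\Hom(M_a,S_i)\ne0$. Hence $\Hom(M_a,N)\ne0$, which proves the claim.

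Since $a\ge a_v$, the object $M_a$ is obtained from $M_{a_v}$ by a sequence of the functors $\phi$. Repeated use of lemma \ref{Lock} gives $m(M_{a_v})=t$. This contradicts the assumption that $v$ is descending.

Finally, let $v_1,\dots,v_q$ be a maximal run of vertices of height $(0,t)$ on our path, with low neighbors $u$ and $u'$ at its two ends. By steps 3 and 4, both $u$ and $u'$ lie in $[v_1]=\dots=[v_q]$. So each run can be replaced by a path of low vertices, contrary to the choice of the path.
\end{proof}

\begin{proof}[Proof of theorem \ref{Klein}]
Take $E=S_0\oplus\bigoplus_{i\ge1}S_i^{\oplus2\delta_i}$. Then
\[ h_E(\zeta)=\max(\zeta(S_0),0)+\sum_{i\ge1}2\delta_i\max(\zeta(S_i),0)\ \ge\ \sum_{i\ge0}\delta_i\zeta(S_i)=1, \]
with equality only for $\zeta=\omega_0$. The vertex $v_0=A_{\hat0}$ has height $(0,1)$, and $U(E)\cap v_0=A_{\hat0}^+$ by lemma \ref{Finite}(3).

Suppose that $v_0$ has a neighbor $u$ of height at most $(0,1)$, say of type $r\ne0$. By lemma \ref{Finite}(1) there is $c\in U(E)\cap u\cap v_0$. Then $c$ is positive and $h_{M_c}(\omega_r)\le1$. Applying \eqref{Reflect} once for each letter of $c$, we find $\zeta\in\mathsf{W}\omega_r$ with $h_E(\zeta)\le1$. This is impossible, since $\omega_0\notin\mathsf{W}\omega_r$.

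By proposition \ref{Connected}, $v_0$ is thus the only vertex of height at most $(0,1)$. If $a$ is as in the theorem, then $aE\iso E$, so $A_{\hat0}a=v_0$. Both $a$ and $a^{-1}$ now lie in $U(E)\cap A_{\hat0}=A_{\hat0}^+$, and so $a=1$.
\end{proof}

\section{Restriction to a subregular slice}\label{Slice}

Fix a simple factor $G_1$ of $G'$, with weights $\X_1$, roots $R_1$, simple roots $\Pi_1$ and Weyl group $W_1$. For $b\in B_\af(G')$ let $b_1$ be its component in $B_\af(G_1)$. Let $Y$ be the preimage of a subregular Slodowy slice in the Springer resolution of $G_1$. Fixing a point over a regular nilpotent element in each of the other factors gives a closed embedding $j:Y\to\Ntil$.

We use the following facts from \cite[Section 3.10]{Ste} and \cite[Sections 6--8]{Slo}. The surface $Y$ is the minimal resolution of a Kleinian singularity, and its exceptional curves are the lines in the subregular Springer fiber. For $\alpha\in\Pi_1$ the intersection $D_\alpha:=Y\cap\Ntil_\alpha$ is transversal and non-empty. It is the disjoint union of the exceptional lines of type $\alpha$. These lines are permuted transitively by the centralizer $\Gamma$ of the $\mathfrak{sl}_2$-triple defining the slice. There is only one of them if $\alpha$ is short. In the simply laced case all roots count as short.

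We are thus in the setting of section \ref{Twists}, with $\Sigma=\Pi_1\cup\{0\}$. The functors $\Phi_s$ are defined on all of $D^b\Coh(Y)$. For $\gamma=\sum n_\alpha\alpha\in\Z R_1$ put $D_\gamma=\sum n_\alpha D_\alpha$, so that $\Ocal_Y(\gamma)\iso\Ocal_Y(-D_\gamma)$. An exceptional divisor is determined by its intersection numbers with the $C_i$. Hence
\begin{equation}\label{Cone}
\text{if the cone of a map }\Ocal_Y(\lambda+\gamma)\to\Ocal_Y(\lambda)\text{ lies in }\Dcal,\text{ then it is }\Ocal_{D_\gamma}(\lambda).
\end{equation}

Say that an auto-equivalence $\Psi$ of $D^b\Coh(Y)$ \emph{represents} $b$ if $Lj^*\circ\J_b\iso\Psi\circ Lj^*$. This relation is compatible with products and inverses, and $-\otimes\Ocal_Y(\lambda)$ represents $\theta_\lambda$. The link with spherical twists is pointed out in the introduction of \cite{BR}. We need it in all types and for the affine generator, so we give the details.

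\begin{lemma}\label{FiniteGen}
The element $T_\alpha$ is represented by $\Phi_\alpha$ if $\alpha\in\Pi_1$, and by the identity otherwise.
\end{lemma}
\begin{proof}
Recall that $Z'_\alpha$ is a Cartier divisor in a $\mathbb{P}^1$-bundle over $\Ntil$. Its restriction over $Y$ is again a Cartier divisor, namely
\[ Z_Y=\Delta\cup\bigcup_{C\subset D_\alpha}C\times C\ \subset Y\times Y, \]
where $D_\alpha$ is empty for $\alpha\notin\Pi_1$. So the base change is Tor-independent, and the functor with kernel $\Ocal_{Z_Y}$ represents $T_\alpha$. There is an exact sequence
\[ 0\to\bigoplus_C\Ocal_C(-1)\boxtimes\Ocal_C(-1)\to\Ocal_{Z_Y}\to\Ocal_\Delta\to0. \]
Each component of its class is non-zero, as the stalks of $\Ocal_{Z_Y}$ are indecomposable. For $S=\Ocal_C(-1)$ we have $S[1]\iso S^\vee[2]$, and
\[ \Hom(\Ocal_\Delta,S\boxtimes S^\vee[2])\iso\Hom(S,S)=k. \]
Up to scalars the components are therefore the coevaluation maps. Since the curves $C$ are disjoint, $\Ocal_{Z_Y}$ is the kernel of the product of the inverse twists.
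\end{proof}

Let $\beta$ be the highest short root of $R_1$. The preimage of $W_1\ltimes\Z R_1$ in $B_\af(G_1)$ is the Artin group of this affine Weyl group. Its generators are the $T_\alpha$ and $T_0=\theta_\beta T_{s_\beta}^{-1}$; see \cite[Chapter 3]{Mac}.

\begin{lemma}\label{AffineGen}
We have $D_\beta=F$, and $T_0$ is represented by $\Phi_0$.
\end{lemma}
\begin{proof}
Choose roots $\beta=\beta_0,\beta_1,\dots,\beta_q=\alpha$ with $\alpha$ simple and $\beta_l=\beta_{l-1}-\alpha_l$, where $\alpha_l$ is simple and $\langle\beta_{l-1},\alpha_l^\vee\rangle=1$. This is possible because $\beta$ is short. Then $\alpha$ is short, and $s_{\alpha_1}\cdots s_{\alpha_q}s_\alpha s_{\alpha_q}\cdots s_{\alpha_1}$ is a reduced word for $s_\beta$. Put $g=T_{\alpha_1}\cdots T_{\alpha_q}$ and $g'=T_{\alpha_q}\cdots T_{\alpha_1}$. By \eqref{Bernstein},
\[ \theta_\beta=g\theta_\alpha g',\qquad T_0=g\,\theta_\alpha T_\alpha^{-1}\,g^{-1}=g\theta_\rho\,T_\alpha\,(g\theta_\rho)^{-1}. \]
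So $T_0$ is represented by the inverse twist in $\Psi\Ocal_{D_\alpha}$, where $\Psi=\Phi_{\alpha_1}\cdots\Phi_{\alpha_q}$.

Each $\Phi_{\alpha_l}$ fixes $\Ocal_Y$, since $\Ocal_C(-1)$ has no cohomology. Applying $\theta_\beta=g\theta_\alpha g'$ to the structure sheaf gives $\Psi\Ocal_Y(\alpha)\iso\Ocal_Y(\beta)$. Hence $\Psi\Ocal_{D_\alpha}\iso\Ocal_{D_\beta}$ by \eqref{Cone}. This sheaf is spherical, so $D_\beta^2=-2$. Since $\beta$ is dominant, $D_\beta\cdot C_i\le0$ for all $i$. Thus $D_\beta$ is the highest root of the $ADE$ lattice spanned by the $C_i$, which is $F$.
\end{proof}

The form $-D_\gamma\cdot D_{\gamma'}$ on $\Z R_1$ is $W_1$-invariant and gives $\beta$ square length $2$. So $\Ocal_Y(\lambda)$ has degree $\langle\lambda,\beta^\vee\rangle$ on $F$. For $\lambda\in\X_1$ put $\zeta^\lambda:=\chi(\Ocal_Y(\lambda),-)\in\V$. Riemann--Roch gives
\begin{gather*}
\zeta^\lambda_\alpha=\langle\lambda,\alpha^\vee\rangle,\qquad\zeta^\lambda_0=1-\langle\lambda,\beta^\vee\rangle,\\
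\chi(S_\alpha,-)=\zeta^\alpha-\zeta^0,\qquad\chi(S_0,-)=\zeta^0-\zeta^\beta.
\end{gather*}
Hence $\lambda\mapsto\zeta^\lambda$ identifies $\X_1\otimes\R$ with $\V$, and the Coxeter group $W_1\ltimes\Z R_1$ with $\mathsf{W}$. This identifies $A$ with the subgroup of $B_\af(G_1)$ generated by $T_0$ and the $T_\alpha$.

\begin{prop}\label{Detect}
Let $b\in B_\af(G')$. If $Lj^*\J_b\Ocal(\lambda)\iso\Ocal_Y(\lambda)$ for all $\lambda\in\Z R_1$, then $b_1=1$.
\end{prop}
\begin{proof}
The other factors of $B_\af(G')$ are represented by the identity, so we may assume that $b=b_1$. Let $\bar b\in W_1\ltimes\X_1$ be its image. Writing $b$ as a word in the $T_\alpha^{\pm1}$ and the Bernstein elements, we obtain
\[ \chi(Lj^*\J_b\Ocal(\lambda),-)=\zeta^{\bar b\lambda}. \]
So $\bar b$ fixes $\Z R_1$ pointwise, and $\bar b=1$. In particular $b\in A$. By lemmas \ref{FiniteGen} and \ref{AffineGen}, $b$ is represented by the corresponding product $\Psi$ of the functors $\Phi_s^{\pm1}$.

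The functor $\Psi$ fixes $\Ocal_Y(\lambda)$ for all $\lambda\in\Z R_1$. By \eqref{Cone} it fixes $S_0=\Ocal_{D_\beta}$, and also $\Ocal_{D_\alpha}$ and $\Ocal_{D_\alpha}(-\alpha)$ for $\alpha\in\Pi_1$. It thus induces a linear automorphism of
\[ \Ext^1_Y(\Ocal_{D_\alpha},\Ocal_{D_\alpha}(-\alpha))=\bigoplus_{C\subset D_\alpha}H^1(C,\Ocal_C(-2)). \]
On a dense open subset of this space the middle term of the extension is $\bigoplus_C\Ocal_C(-1)^{\oplus2}$. This subset meets its image under the automorphism. So $\Psi$ fixes $S_\alpha^{\oplus2}$, and by the Krull--Schmidt property it fixes $S_\alpha$. Theorem \ref{Klein} gives $b=1$.
\end{proof}

Applying the proposition to each simple factor gives the following.

\begin{cor}\label{BRfaithful}
The kernel of the action of $B_\af$ on $D^b\Coh(T^*\flag)$ is $\{\theta_\lambda\mid\lambda\in\X_0\}$.
\end{cor}

\section{Koszul duality}

The potential on $\gtil\times\g^*$ vanishes on the closed subvariety
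\[ \gtil\times_\flag\Ntil=\{(x,\bfr,\xi)\mid x\in\bfr,\ \xi\in\bfr^\perp\}. \]
Pulling a complex on $\Ntil$ back to this subvariety and regarding it as a factorization defines a functor
\[ \Xi:D^b\Coh^G(\Ntil)\to\Ccal_{\g^*}. \]
Put $\Xi_P:=L(\id\times\mu)^*\circ\Xi$. We use the same notation for $G'$. The next lemma is a matrix factorization form of the compatibility of linear Koszul duality with the braid generators, found by Mirkovi\'c and Riche \cite{MR}.

\begin{lemma}\label{Koszul}
Let $b\in B_\af(G')$ and $b'=\theta_\rho b\theta_\rho^{-1}$. For every $\Fcal\in D^b\Coh^{G'}(\Ntil)$ the objects $b\,\Xi_P(\Fcal)$ and $\Xi_P(\J_{b'}\Fcal)$ are isomorphic up to a shift.
\end{lemma}
\begin{proof}
By proposition \ref{Action} we may take $P=\g^*$. The elements $b$ with this property form a subgroup, which contains all $\theta_\lambda$. So let $b=T_\alpha$, and represent $\Fcal$ by a bounded complex of equivariant vector bundles.

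Let $H$ be the total space of $\bfr_1\oplus\bfr_2^\perp$ over $\flag_\alpha$. It has the maps
\[ \pi:H\to\gtil\times\g^*,\qquad\pi':H\to\Ntil, \]
sending $(\bfr_1,\bfr_2,x,\xi)$ to $(x,\bfr_1,\xi)$ and to $(\bfr_2,\xi)$. The class of $x$ is a section $\ell$ of $L$ on $H$, and $w\circ\pi=\ell\eta$ with $\eta$ as in section \ref{Kernels}.

The terms of $\Xi(\Fcal)$ are pulled back from $\flag\times\g^*$, over which both $\gtil\times\g^*$ and $Z_\alpha\times\g^*$ are flat. So $Lq_2^*$ can be computed termwise, and
\[ T_\alpha\Xi(\Fcal)\iso R\pi_*(\Ocal_{\{\ell=0\}}\otimes\pi'^*\Fcal). \]
Tensor the exact sequence
\[ 0\to\Ocal_{\{\eta=0\}}\otimes L^{-1}\xrightarrow{\ \ell\ }\Ocal_{\{\ell\eta=0\}}\to\Ocal_{\{\ell=0\}}\to0 \]
with $\pi'^*\Fcal$. By lemma \ref{Fold} the middle term is zero as a factorization. Hence
\[ T_\alpha\Xi(\Fcal)\iso R\pi_*(\Ocal_{\{\eta=0\}}\otimes L^{-1}\otimes\pi'^*\Fcal)[1]. \]
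Now $\{\eta=0\}=\gtil\times_\flag Z'_\alpha$ and $L^{-1}=\Ocal(\rho,-\rho)$. By flat base change along $\gtil\times_\flag\Ntil\to\Ntil$, the right hand side is $\Xi(\J_{\theta_\rho}\J_{T_\alpha}\J_{\theta_{-\rho}}\Fcal)[1]$.
\end{proof}

\begin{proof}[Proof of main theorem \ref{Main}]
Part (2) follows from proposition \ref{Degenerate}.

(1) Let $b$ fix every object of $\Ccal_P$ up to isomorphism, and put $b'=\theta_\rho b\theta_\rho^{-1}$. Fix a simple factor $G_1$ and use the notation of section \ref{Slice}. Choose $p\in P$ such that $e=\mu(p)$ is nilpotent and not regular in that factor. Let $\flag_e\subset\Ntil$ be its Springer fiber. For $\lambda\in\Z R_1$ put $\Fcal=\J_{b'}\Ocal(\lambda)$. The object $\Xi_P(\Ocal(\lambda))$ is $G$-equivariant, so it is fixed by $b$. By lemma \ref{Koszul} it is isomorphic to a shift of $\Xi_P(\Fcal)$.

Forget equivariance and pull back along the map $\flag\to\gtil\times P$, $\bfr\mapsto(0,\bfr,p)$, on which the potential vanishes. Let $i:\Ntil\to\flag\times\g^*$ be the inclusion and let $i_e:\flag\to\flag\times\g^*$ be the map $\bfr\mapsto(\bfr,e)$. We find that
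\begin{equation}\label{Fiber}
Li_e^*i_*\Fcal\quad\text{and}\quad Li_e^*i_*\Ocal(\lambda)
\end{equation}
are isomorphic up to a shift in $\DMF(\flag,0)$.

The map $i$ is the inclusion of a subbundle of corank $\dim\bfr$. So at a point of $\flag_e$, the total dimension of the cohomology of the derived fiber of $i_*\Fcal$ is $2^{\dim\bfr}$ times that of $\Fcal$. By \eqref{Fiber} the derived fibers of $\Fcal$ along $\flag_e$ are one-dimensional. Let $\Omega\subset\Ntil$ be the open set on which $\Fcal$ is locally a shifted line bundle. It is $G$-stable and connected, and it contains $\flag_e$. Over the regular nilpotent orbit each $Z'_\alpha$ is the diagonal, so there $\Fcal$ is a line bundle in degree $0$. Hence $\Fcal|_\Omega$ is a line bundle in degree $0$. It is the restriction of $\det\Fcal$, which is isomorphic to $\Ocal(\lambda')$ for some weight $\lambda'$ of $G'$.

Let $\mathcal{T}$ be the direct sum of the cohomology sheaves of $Li_e^*i_*\Ocal$. Its support is $\flag_e$. Taking cohomology in \eqref{Fiber} gives $\mathcal{T}\otimes\Ocal(\lambda')\iso\mathcal{T}\otimes\Ocal(\lambda)$. For every $\alpha\in\Pi_1$ the fiber $\flag_e$ contains a line of type $\alpha$, on which $\mathcal{T}$ has positive rank. Comparing degrees on this line gives $\langle\lambda'-\lambda,\alpha^\vee\rangle=0$. Thus $\Ocal_Y(\lambda')\iso\Ocal_Y(\lambda)$.

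The image of $\Ntil\setminus\Omega$ in $\g^*$ is closed and $G$-stable, and it does not contain $e$. Every point of $j(Y)$ lies over an element whose orbit closure contains $e$. Therefore $j(Y)\subset\Omega$, and $Lj^*\Fcal\iso\Ocal_Y(\lambda)$. Proposition \ref{Detect} gives $b'_1=1$, so $b_1=1$. As this holds for every simple factor, $b=\theta_\lambda$ with $\lambda\in\X\cap\X_0(G')=\X_0$.

(3) The moment map vanishes on the zero section $X\subset T^*X$, so (1) applies. For $\lambda\in\X_0$ the element $\theta_\lambda$ acts by tensoring with the pull-back of the equivariant line bundle $\Ocal_X\otimes\lambda$. It acts as the identity if this bundle is trivial in $\Pic^G(X)$.

Conversely, suppose that $\theta_\lambda$ acts as the identity. The sheaf $\Ocal_{\gtil\times X}$ is killed by $w$, so it is an object of $\Ccal_{T^*X}$. Its pull-back to $\flag\times T^*X$ is a factorization of zero whose only cohomology is the equivariant sheaf $\Ocal_{\flag\times X}$. Hence $\Ocal_{\flag\times X}\otimes\lambda\iso\Ocal_{\flag\times X}$ equivariantly. Pushing forward to $X$ gives $\Ocal_X\otimes\lambda\iso\Ocal_X$.
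\end{proof}

\begin{thebibliography}{GTW}
\bibitem[AK]{AK} S. Arkhipov and T. Kanstrup, \emph{Braid group actions on matrix factorizations}, arXiv:1510.07588.
\bibitem[BFK]{BFK} M. Ballard, D. Favero and L. Katzarkov, \emph{A category of kernels for equivariant factorizations and its implications for Hodge theory}, Publ. Math. IH\'ES 120 (2014).
\bibitem[BKT]{BKT} P. Baumann, J. Kamnitzer and P. Tingley, \emph{Affine Mirkovi\'c--Vilonen polytopes}, Publ. Math. IH\'ES 120 (2014).
\bibitem[BR]{BR} R. Bezrukavnikov and S. Riche, \emph{Affine braid group actions on derived categories of Springer resolutions}, Ann. Sci. \'Ec. Norm. Sup\'er. 45 (2012), arXiv:1101.3702.
\bibitem[BT]{BT} C. Brav and H. Thomas, \emph{Braid groups and Kleinian singularities}, Math. Ann. 351 (2011).
\bibitem[Bri]{Bri} T. Bridgeland, \emph{Stability conditions and Kleinian singularities}, Int. Math. Res. Not. (2009).
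\bibitem[BS]{BS} E. Brieskorn and K. Saito, \emph{Artin-Gruppen und Coxeter-Gruppen}, Invent. Math. 17 (1972).
\bibitem[Del]{Del} P. Deligne, \emph{Les immeubles des groupes de tresses g\'en\'eralis\'es}, Invent. Math. 17 (1972).
\bibitem[EP]{EP} A. I. Efimov and L. Positselski, \emph{Coherent analogues of matrix factorizations and relative singularity categories}, Algebra Number Theory 9 (2015).
\bibitem[FLL]{FLL} Y.-W. Fan, T.-J. Lee and C. Li, \emph{Contractibility of stability spaces of K3 categories I: A convexity criterion}, arXiv:2612.42107.
\bibitem[GTW]{GTW} A. Gadbled, A.-L. Thiel and E. Wagner, \emph{Categorical action of the extended braid group of affine type $A$}, arXiv:1504.07596.
\bibitem[HL]{HL} E. Heng and A. M. Licata, \emph{Stability conditions on Calabi--Yau categories associated to Coxeter groups}, preprint (2024).
\bibitem[IUU]{IUU} A. Ishii, K. Ueda and H. Uehara, \emph{Stability conditions on $A_n$-singularities}, J. Differential Geom. 84 (2010), arXiv:math/0609551.
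\bibitem[KV]{KV} M. Kapranov and E. Vasserot, \emph{Kleinian singularities, derived categories and Hall algebras}, Math. Ann. 316 (2000).
\bibitem[KS]{KS} M. Khovanov and P. Seidel, \emph{Quivers, Floer cohomology, and braid group actions}, J. Amer. Math. Soc. 15 (2002).
\bibitem[Mac]{Mac} I. G. Macdonald, \emph{Affine Hecke algebras and orthogonal polynomials}, Cambridge University Press, 2003.
\bibitem[MR]{MR} I. Mirkovi\'c and S. Riche, \emph{Iwahori--Matsumoto involution and linear Koszul duality}, Int. Math. Res. Not. (2015).
\bibitem[OR]{OR} A. Oblomkov and L. Rozansky, \emph{Affine braid group, JM elements and knot homology}, arXiv:1702.03569.
\bibitem[O1]{O1} OpenAI, \emph{Harmonic heights and the Artin $K(\pi,1)$ conjecture}, preprint (September 2026), github.com/openai/math.
\bibitem[O2]{O2} OpenAI, \emph{Parabolic intersections in Artin groups}, preprint (September 2026), github.com/openai/math.
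\bibitem[Orl]{Orl} D. Orlov, \emph{Matrix factorizations for nonaffine LG-models}, Math. Ann. 353 (2012).
\bibitem[ST]{ST} P. Seidel and R. Thomas, \emph{Braid group actions on derived categories of coherent sheaves}, Duke Math. J. 108 (2001).
\bibitem[Slo]{Slo} P. Slodowy, \emph{Simple singularities and simple algebraic groups}, Lecture Notes in Math. 815, Springer, 1980.
\bibitem[Ste]{Ste} R. Steinberg, \emph{Conjugacy classes in algebraic groups}, Lecture Notes in Math. 366, Springer, 1974.
\bibitem[VdB]{VdB} M. Van den Bergh, \emph{Three-dimensional flops and noncommutative rings}, Duke Math. J. 122 (2004).
\bibitem[vdL]{vdL} H. van der Lek, \emph{The homotopy type of complex hyperplane complements}, thesis, Nijmegen, 1983.
\end{thebibliography}

\end{document}
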